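\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[mathscr]{euscript}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Pro}{\mathscr{P}}
\newcommand{\Def}{\mathscr{CC}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\III}{\mathrm{I\!I\!I}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\AB}{AB}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
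\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Simultaneous uniformization along the conformal limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Each end of a convex cocompact hyperbolic $3$-manifold contains, for every $k\in(-1,0)$, a unique closed convex surface of constant curvature $k$. It has been an open question whether the conformal classes of the second fundamental forms of these surfaces are global coordinates on the deformation space, as the conformal structures at infinity are by the Ahlfors--Bers theorem. In this article we prove that they are. The surfaces arise from the flat connections of Gaiotto's conformal limit, and so each of them carries a disk of Beltrami differentials. We show that every point of this disk gives global coordinates, and we deduce a simultaneous uniformization theorem for the whole family of connections.
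\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The description of a hyperbolic $3$-manifold in terms of data on its boundary is a classical theme. Its model is Bers' simultaneous uniformization theorem \cite{bers}, according to which any two conformal structures on a closed surface appear at infinity in exactly one quasi-Fuchsian manifold. More generally, the space $\Def(M)$ of convex cocompact hyperbolic structures on a manifold $M$ is parametrized by the Teichm\"uller space $\T(\partial M)$. Thurston conjectured that the conformal boundary may be replaced by the boundary of the convex core, with either its bending lamination or its induced metric. Both conjectures have now been proved by Dular and Schlenker \cite{ds24,ds26}.

Between the convex core and infinity lies Labourie's foliation by \emph{$k$-surfaces}, that is, convex surfaces of constant curvature $k\in(-1,0)$ \cite{lab91}. A $k$-surface has three natural conformal structures, those of its fundamental forms $\I$, $\II$ and $\III$. By the work of Labourie \cite{lab92b} and Schlenker \cite{schlenker}, the first parametrizes $\Def(M)$ and the third determines a point of it. The second is the structure for which the surface is described by a holomorphic quadratic differential \cite{lab92a}, and it is the natural counterpart of the conformal structure at infinity. Mazzoli \cite{mazzoli} showed that this description tends to the Schwarzian parametrization as $k\to0$, and extended McMullen's reciprocity \cite{mcmullen} to it. The corresponding analogue of Bers' theorem was left open:
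\begin{quote}
\emph{Do the conformal classes of the second fundamental forms of the $k$-surfaces parametrize $\Def(M)$?}
\end{quote}
We use Higgs bundles to answer this question affirmatively, for every $M$ and every $k$.

Let us describe the setting. A holomorphic quadratic differential $q$ on a closed Riemann surface $X$ defines a Higgs bundle in a Hitchin component \cite{hitchin}. Gaiotto's conformal limit \cite{gaiotto,dfk} attaches to it a family $\nabla_R$ of flat connections, which is Fuchsian at $R=1$ and is an oper at $R=0$. Silva and Gothen \cite{sg} showed that every $\nabla_R$ is the holonomy of a complex projective structure $\cP_R(X,q)$. They read off from the connection a Beltrami differential $R^2m$, where $|m|<1$ by the maximum principle, and they reach $R=0$ by a rescaling symmetry of Hitchin's equation. For $0<R<1$ the structure $\cP_R(X,q)$ lies at infinity of a $k$-surface with
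\[
k=-\frac{4R^2}{(1+R^2)^2}.
\]
The conformal structures $X_{tm}$, with $|t|\le1$, then contain all those mentioned above. For $t=1$, $0$ and $-1$ they are the classes of $\I$, $\II$ and $\III$, and for $t=R^2$ one obtains the structure at infinity.

Our results are the following.

\begin{theorem*}
Let $M$ be a compact oriented $3$-manifold whose interior admits a convex cocompact hyperbolic structure, and whose boundary components $S_1,\dots,S_n$, with $n\ge1$, have genus at least two. Choose $k_1,\dots,k_n\in(-1,0)$, and consider the $k_j$-surface in the end facing $S_j$.
\begin{enumerate}
\item The conformal classes of the second fundamental forms of these surfaces define a diffeomorphism $\Def(M)\to\T(\partial M)$.
\item The same holds for the conformal structures $X_{t_jm}$, for any complex numbers $t_j$ with $|t_j|<1$. In particular, it holds for the conformal classes of $\I+2\tau_j\II+\tau_j^2\III$, for any $\tau_j>0$.
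\item Let $X$ and $Y$ be marked Riemann surfaces of the same genus $\geq 2$ and opposite orientations, and let $R,R'\in[0,1)$. There is exactly one pair of quadratic differentials $(q,q')$ such that $\cP_R(X,q)$ and $\cP_{R'}(Y,q')$ form the boundary at infinity of a quasi-Fuchsian manifold. As $Y$ varies, $q$ ranges diffeomorphically over a bounded domain in $H^0(X,K^2)$.
\end{enumerate}
\end{theorem*}

Statements (1) and (2) are contained in Theorem~\ref{main}, and statement (3) in Corollaries~\ref{bers} and~\ref{slice}. The case $t_j=R_j^2$ of (2) is the Ahlfors--Bers theorem, which is used in the proof. We know of no other previously established case. Schlenker \cite{schlenker} also prescribes linear combinations of the three fundamental forms, but he prescribes them as Riemannian metrics. On a $k$-surface these metrics have in general a variable curvature which is not known in advance, so his results concern a different boundary problem.

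The proof rests on an indefinite quadratic form $G$ on the space of pairs $(X,q)$. The bound $|m|<1$ makes $G$ positive on the variations which fix $X_{tm}$. Schlenker's infinitesimal rigidity theorem makes a weighted sum of the forms $G$ non-degenerate on the variations which come from $\Def(M)$. Its signature is therefore independent of $R$, and at the conformal limit it is seen to be negative definite. Hence our map is a local diffeomorphism. A second use of the bound on $m$ shows that it is proper.

Several ingredients have precedents. The disk $t\mapsto X_{tm}$ is a complex landslide in the sense of Bonsante, Mondello and Schlenker \cite{bms1}, and the symplectic facts we need are known \cite{bms2,mazzoli}; we reprove them to fix the constants. The form $G$ should be compared with the neutral metric of Mazzoli, Seppi and Tamburelli \cite{mst}. Our integration by parts is of the kind used for grafting in \cite{sw,dw}. The device of deducing definiteness from rigidity and continuity was used by Choi and Series \cite{cs} for convex cores bent along closed curves.

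The paper is arranged as follows. In Section~\ref{sec:limit} we recall the results of \cite{sg} and translate them into the language of $k$-surfaces. Section~\ref{sec:cc} collects what we need about convex cocompact manifolds. The form $G$ is constructed in Section~\ref{sec:form}, where we also prove its positivity. Section~\ref{sec:main} contains the main theorem. In Section~\ref{sec:interpretation} we derive its consequences for quasi-Fuchsian manifolds and raise some questions.

\section{The conformal limit and surfaces of constant curvature}\label{sec:limit}

\subsection{Preliminaries}
Let $S$ be a closed connected oriented surface of genus at least two. We write $\T(S)$ for its Teichm\"uller space and $\Pro(S)$ for the space of marked complex projective structures. The smooth structure of $\Pro(S)$ makes the holonomy map a local diffeomorphism \cite{dumas}. We denote by $\M(S)\to\T(S)$ the bundle of pairs $(X,Q)$ with $Q\in H^0(X,K^2)$.

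For each $(X,Q)$ there is a unique Hermitian metric $h=h(X,Q)$ on $K^{1/2}$ which solves the vortex equation
\begin{equation}\label{vortex}
\partial_{\bar z}\partial_z\log h=|Q|^2h^2-h^{-2},
\end{equation}
see \cite{hitchin,wolf}. The linearization of \eqref{vortex} is invertible by the maximum principle, so $h$ depends smoothly on $(X,Q)$. The expression
\[
m=\ov{Q}\,h^2
\]
defines a section of $\ov{K}\otimes K^{-1}$.

Consider now the Higgs bundle $K^{1/2}\oplus K^{-1/2}$ with Higgs field $\begin{psmallmatrix}0&q\\1&0\end{psmallmatrix}$. By \cite[Proposition 2.9]{sg}, the solution of its $R$-scaled Hitchin equation is $R\,h(X,R^2q)$. Therefore the family of flat connections in the conformal limit, for $\hbar=1$, is
\begin{equation}\label{family}
\nabla_R=d+\begin{pmatrix}
\partial\log h & q\,dz+h^{-2}d\bar z\\
dz+R^2m\,d\bar z & -\partial\log h
\end{pmatrix},
\end{equation}
where $h$ and $m$ are those of $(X,Q)$ with
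\[
Q=R^2q.
\]
In this form the family is visibly smooth in $(R,X,q)$ up to $R=0$.

\begin{theorem}[{\cite[Theorems 2.12 and 4.1, Lemma 4.3]{sg}}]\label{sgtheorem}
One has $|m|<1$ everywhere on $X$. For $0\le R<1$, the connection $\nabla_R$ and the line subbundle $K^{1/2}$ define a projective structure $\cP_R(X,q)$, compatible with the Riemann surface $X_{R^2m}$ determined by the Beltrami differential $R^2m$.
\end{theorem}

For Hitchin components, the bound on $m$ is already in \cite{hitchin}. At $R=0$ the connection is the Fuchsian oper of $X$ translated by $q$. Thus $\cP_0\colon\M(S)\to\Pro(S)$ is, up to a constant factor on the fibers, the Schwarzian parametrization, and it is a diffeomorphism \cite{dumas}.

\begin{remark}
Nothing is lost by taking $\hbar=1$. The connection with parameters $(\hbar,R,q)$ is conjugate, by a constant diagonal matrix, to the one with parameters $(1,|\hbar|R,\hbar^{-2}q)$.
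\end{remark}

\begin{definition}
For $t\in\CC$ with $|t|\le1$, let $\pi_t\colon\M(S)\to\T(S)$ be the smooth map $\pi_t(X,Q)=X_{tm}$.
\end{definition}

Since $|tm|\le|t|$, the Teichm\"uller distance satisfies
\begin{equation}\label{distance}
d_{\T}\bigl(X,\pi_t(X,Q)\bigr)\le\artanh|t|\qquad\text{for }|t|<1,
\end{equation}
whatever the differential $Q$ may be.

\subsection{The family in a unitary frame}
We shall need to vary $X$, so we rewrite the data without reference to a complex structure. Fix a Hermitian line bundle $T$ isomorphic to the tangent bundle of $S$. In a local unit frame, a unitary connection on $T$ is $d_A=d+iA$ with $A$ real.

\begin{definition}
A \emph{triple} $(\theta,\psi,A)$ consists of a unitary connection $A$ and two $T$-valued $1$-forms, such that $\theta\colon TS\to T$ is an orientation preserving isomorphism and
\begin{equation}\label{triple}
d_A\theta=d_A\psi=0,\qquad \theta\wedge\ov\psi=0,\qquad dA=2i\bigl(\theta\wedge\ov\theta+\psi\wedge\ov\psi\bigr).
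\end{equation}
\end{definition}

A pair $(X,Q)$ gives the triple
\begin{equation}\label{frame}
\theta=h^{-1}dz,\qquad \psi=\ov{Q}\,h\,d\bar z=m\,\ov\theta,\qquad iA=(\ov\partial-\partial)\log h .
\end{equation}
Conversely, given a triple, let $X$ be the complex structure for which $\theta$ has type $(1,0)$, and choose the frame so that $\theta=h^{-1}dz$ with $h>0$. The equations \eqref{triple} then say that $A$ and $\psi$ are as in \eqref{frame}, that $Q=\theta\ov\psi$ is holomorphic, and that \eqref{vortex} holds. Hence $\M(S)$ is the space of triples modulo the unitary automorphisms of $T$ which cover diffeomorphisms isotopic to the identity.

Let $\nu=\frac i2\theta\wedge\ov\theta$, a positive area form. The last equation in \eqref{triple} reads
\begin{equation}\label{curvature}
dA=4(1-|m|^2)\,\nu .
\end{equation}
The point $\pi_t(X,Q)$ is the conformal class of the metric $|\theta+t\psi|^2$. When $|t|=1$, the area form of this metric is $(1-|m|^2)\nu$ and its Levi-Civita connection is $A$, so it has constant curvature $-4$.

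For $R>0$, passing to a unitary frame and conjugating by a constant diagonal matrix turns \eqref{family} into $d+\mathcal A_R$, where
\begin{equation}\label{unitary}
\mathcal A_R=\begin{pmatrix}
-\frac i2A & R\,\ov\theta+R^{-1}\ov\psi\\[2pt]
R^{-1}\theta+R\,\psi & \frac i2A
\end{pmatrix}.
\end{equation}

\subsection{The associated surfaces}
By an \emph{equivariant $k$-surface} we mean an immersion $\widetilde S\to\HH^3$, equivariant for a representation of $\pi_1(S)$ in $\mathrm{PSL}(2,\CC)$, which has intrinsic curvature $k$ and positive definite second fundamental form. Its \emph{Gauss map} sends a point to the endpoint of the normal ray on the concave side, and we require this map to preserve orientation. We consider such surfaces up to isometries of $\HH^3$ and isotopies of $S$.

\begin{proposition}\label{surface}
Let $R=e^{-s}\in(0,1)$ and $k=-1/\cosh^2s$. Then $\cP_R(X,q)$ is developed by the Gauss map of an equivariant $k$-surface with fundamental forms
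\begin{gather*}
\I=4\cosh^2\!s\;|\theta+\psi|^2,\qquad \III=4\sinh^2\!s\;|\theta-\psi|^2,\\
\II=4\sinh s\cosh s\,(1-|m|^2)\,|\theta|^2 .
\end{gather*}
Every equivariant $k$-surface arises in this way from a unique $(X,q)\in\M(S)$.
\end{proposition}

\begin{proof}
Let $F$ be a solution of $F^{-1}dF=\mathcal A_R$ on $\widetilde S$. The developing map of $\cP_R(X,q)$ is the line spanned by the first column of $F$. Let $f_r$ be the projection of $F\cdot\diag(e^{r/2},e^{-r/2})$ to $\HH^3=\mathrm{SL}(2,\CC)/\mathrm{SU}(2)$. The curves $r\mapsto f_r(x)$ are unit speed geodesics, and as $r\to+\infty$ they tend to the developing map.

For fixed $r$, the differential of $f_r$ is the Hermitian part of the conjugated form $\mathcal A_R$. This part is off-diagonal, so the geodesics are normal to $f_r$. Its lower left entry is
\[
\cosh r\,\cosh s\,(\theta+\psi)+\sinh r\,\sinh s\,(\theta-\psi),
\]
and the metric induced by $f_r$ is four times the square of its modulus. That metric is also $\cosh^2\!r\;\I+2\sinh r\cosh r\;\II+\sinh^2\!r\;\III$, in terms of the fundamental forms of $f_0$. The three formulas follow. Since $|m|<1$, the map $f_0$ is an immersion with $\II>0$, and $\I$ has curvature $k$.

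Conversely, take a $k$-surface with shape operator $B$. Choose a $T$-valued coframe $e$ with $\I=4\cosh^2\!s\,|e|^2$, let $A$ be its Levi-Civita connection, and define $\theta$ and $\psi$ by
\[
\theta+\psi=e,\qquad \theta-\psi=\coth s\;(e\circ B).
\]
The Codazzi equation gives $d_A\theta=d_A\psi=0$. By the Gauss equation, $\coth s\cdot B$ is a positive self-adjoint operator of determinant one. Hence $\theta$ preserves orientation and $\theta\wedge\ov\psi=0$. The last equation in \eqref{triple} expresses the curvature of $\I$. We have thus recovered the triple, and a surface is determined by $\I$ and $B$.
\end{proof}

In particular $\pi_1$, $\pi_0$ and $\pi_{-1}$ are the conformal classes of $\I$, $\II$ and $\III$. More generally, for $\tau>0$,
\begin{equation}\label{tau}
[\,\I+2\tau\II+\tau^2\III\,]=\pi_t(X,Q),\qquad t=\frac{1-\tau\sqrt{1+k}}{1+\tau\sqrt{1+k}}\in(-1,1).
\end{equation}

\begin{theorem}[Labourie \cite{lab91,lab92a}]\label{labourie}
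Let $k\in(-1,0)$. Every $Z\in\Pro(S)$ is developed by the Gauss map of a unique equivariant $k$-surface. This surface descends to a closed embedded convex surface in the hyperbolic end determined by $Z$, isotopic to the boundary at infinity.
\end{theorem}

\subsection{The symplectic form}
A \emph{representative} of a tangent vector $v$ to $\M(S)$ is the derivative $(\dot\theta,\dot\psi,\dot A)$ of a smooth path of triples whose image in $\M(S)$ has velocity $v$. Triples can be chosen smoothly over small open subsets of $\M(S)$. Hence every vector has a representative, representatives can be added, and any two of them are the partial derivatives of a two-parameter family. We may also modify a representative by any infinitesimal automorphism.

For $T$-valued $1$-forms we use the symmetric pairing
\[
\langle\alpha,\beta\rangle=\re\int_S\tfrac i2\,\alpha\wedge\ov\beta .
\]
It is indefinite: if $\alpha=a\theta+b\ov\theta$, then $\langle\alpha,\alpha\rangle=\int_S(|a|^2-|b|^2)\nu$.

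Identify $\M(S)$ with the cotangent bundle of $\T(S)$, by letting $Q$ act on a Beltrami differential $b$ as $\re\int_S bQ\,dx\,dy$. Let $\lambda$ be the Liouville form and $\omega=d\lambda$ the canonical symplectic form.

\begin{proposition}\label{symplectic}
For any representatives of $v$ and $v'$,
\begin{equation}\label{omega}
\omega(v,v')=\langle\dot\theta,\dot\psi'\rangle-\langle\dot\theta',\dot\psi\rangle ,
\end{equation}
and the corresponding variations of the connection \eqref{unitary} satisfy
\begin{equation}\label{goldman}
\im\int_S\tr\bigl(\dot{\mathcal A}_R\wedge\dot{\mathcal A}_R'\bigr)=-2\,(R^{-2}-R^2)\,\omega(v,v').
\end{equation}
\end{proposition}

\begin{proof}
In the frame \eqref{frame}, write $\dot\theta=a\theta+b\ov\theta$. Then $b$ is the Beltrami differential of the variation of $X$, and
\[
-\langle\dot\theta,\psi\rangle=\re\int_S b\,\ov m\,\nu=\re\int_S bQ\,dx\,dy=\lambda(v).
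\]
Differentiating along a two-parameter family gives \eqref{omega}. Next, put $p=\dot\theta\wedge\ov{\dot\psi'}-\dot\theta'\wedge\ov{\dot\psi}$. Expanding \eqref{unitary}, we find that $\tr(\dot{\mathcal A}_R\wedge\dot{\mathcal A}'_R)$ is the sum of $R^{-2}p+R^2\ov p$ and a real form. Finally $\im\int_Sp=-2\omega(v,v')$ by \eqref{omega}.
\end{proof}

The integral in \eqref{goldman} is Goldman's pairing \cite{goldman}. It depends only on the cohomology classes of the two variations, that is, on the variations of the holonomy.

\begin{corollary}\label{diffeo}
For every $R\in[0,1)$ the map $\cP_R\colon\M(S)\to\Pro(S)$ is a diffeomorphism. The point $\cP_R^{-1}(Z)$ depends smoothly on $(R,Z)\in[0,1)\times\Pro(S)$.
\end{corollary}

\begin{proof}
The case $R=0$ was noted above. For $R>0$ the map is bijective by Proposition~\ref{surface} and Theorem~\ref{labourie}. If a variation of $(X,q)$ does not change the holonomy, then by \eqref{goldman} the corresponding variation of $(X,Q)$ lies in the kernel of $\omega$, so it vanishes. Thus $\cP_R$ is an immersion between manifolds of the same dimension. The family \eqref{family} is smooth up to $R=0$, so the last statement follows from the inverse function theorem.
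\end{proof}

\section{Convex cocompact manifolds}\label{sec:cc}

This section recalls two known theorems and puts them in the form in which they will be used.

\subsection{The deformation space}
Let $M$ be as in the introduction, and let $\Def(M)$ be the space of convex cocompact hyperbolic structures on its interior, up to isotopy. We give each $S_j$ the boundary orientation and write
\[
\T(\partial M)=\prod_j\T(S_j),\qquad \M(\partial M)=\prod_j\M(S_j).
\]
A structure $\sigma\in\Def(M)$ induces at infinity projective structures $Z_j(\sigma)\in\Pro(S_j)$, whose holonomies are the restrictions of the holonomy of $\sigma$.

\begin{theorem}[Ahlfors, Bers, Kra, Marden, Maskit; see \cite{bers,marden,cm}]\label{ab}
The space $\Def(M)$ is a smooth manifold, locally diffeomorphic through the holonomy to the character variety of $\pi_1(M)$. The maps $Z_j$ are smooth, and their underlying conformal structures define a diffeomorphism $\AB\colon\Def(M)\to\T(\partial M)$.
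\end{theorem}

The following is the infinitesimal rigidity statement on which Theorems 0.1 and 0.2 of \cite{schlenker} are based.

\begin{theorem}[Schlenker \cite{schlenker}]\label{rigidity}
Consider a hyperbolic metric on the compact manifold $M$ for which $\partial M$ is smooth and has positive definite second fundamental form. A first order deformation through hyperbolic metrics which does not change the induced metric of $\partial M$ is trivial. The same is true of one which does not change the third fundamental form.
\end{theorem}

\subsection{The Higgs bundles of the ends}
\begin{definition}
For $\bR=(R_1,\dots,R_n)\in[0,1)^n$, define $\iota_\bR\colon\Def(M)\to\M(\partial M)$ by
\[
\iota_\bR(\sigma)=\bigl(X_j,\,R_j^2q_j\bigr)_j,\qquad\text{where }(X_j,q_j)=\cP_{R_j}^{-1}\bigl(Z_j(\sigma)\bigr).
\]
\end{definition}

By Corollary~\ref{diffeo}, the point $\iota_\bR(\sigma)$ depends smoothly on $(\bR,\sigma)\in[0,1)^n\times\Def(M)$. Theorem~\ref{sgtheorem} gives
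\begin{equation}\label{infinity}
(\pi_{R_1^2}\times\dots\times\pi_{R_n^2})\circ\iota_\bR=\AB,\qquad \iota_{\mathbf 0}=(\AB,0).
\end{equation}
If $R_j>0$, then the $j$-th component of $\iota_\bR(\sigma)$ is the pair $(X,Q)$ of the $k_j$-surface in the $j$-th end, where $k_j=-4R_j^2/(1+R_j^2)^2$. Each $k_j\in(-1,0)$ corresponds to exactly one $R_j\in(0,1)$.

We denote by $L_+$ and $L_-$ the kernels of $d\pi_1$ and $d\pi_{-1}$ in a tangent space of $\M(S)$. We use the same symbols for the direct sums of these kernels in a tangent space of $\M(\partial M)$. For $\bR\in(0,1)^n$ we put
\[
\delta_j=R_j^{-2}-R_j^2>0,\qquad \omega_\bR=\sum_j\delta_j\,\omega_j ,
\]
where $\omega_j$ is the form $\omega$ of the factor $\M(S_j)$. This is a symplectic form on $\M(\partial M)$.

\begin{proposition}\label{lagrangian}
Let $\bR\in(0,1)^n$ and $\sigma\in\Def(M)$. Then $d\iota_\bR$ is injective at $\sigma$, and its image $W$ is Lagrangian for $\omega_\bR$ and satisfies $W\cap L_+=W\cap L_-=0$.
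\end{proposition}

\begin{proof}
The $k_j$-surfaces bound a compact convex domain diffeomorphic to $M$, which varies smoothly with $\sigma$. Suppose that $d\iota_\bR(w)\in L_+$. The induced metrics on the boundary of the domain have fixed constant curvatures, and their conformal classes do not vary in the direction $w$. After an isotopy, the metrics themselves do not vary. By Theorem~\ref{rigidity} the deformation is trivial, so it does not change the holonomy, and $w=0$. The same argument applies to $L_-$ and the third fundamental form. This proves the injectivity and the two transversality statements.

Two vectors $w,w'\in T_\sigma\Def(M)$ are represented by closed $1$-forms $\eta,\eta'$ on $M$ with values in the flat adjoint bundle. By Stokes' theorem $\sum_j\int_{S_j}\tr(\eta\wedge\eta')=0$. Taking imaginary parts and using \eqref{goldman}, we see that $W$ is isotropic. Its dimension is that of $\T(\partial M)$, so it is Lagrangian.
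\end{proof}

\section{A quadratic form on the space of Higgs bundles}\label{sec:form}

In this section we work at a point $(X,Q)\in\M(S)$, with a fixed triple $(\theta,\psi,A)$ and $\psi=m\ov\theta$.

\subsection{Normal representatives}
\begin{definition}
A representative $(\dot\theta,\dot\psi,\dot A)$ is \emph{normal} if $\dot A=0$ and
\begin{equation}\label{normal}
\dot\theta=m\ov c\;\theta+b\,\ov\theta,\qquad \dot\psi=m\ov b\;\theta+c\,\ov\theta
\end{equation}
for some $b$ and $c$. To a normal representative we associate the number
\begin{equation}\label{G}
G=\langle\dot\theta,\dot\theta\rangle-\langle\dot\psi,\dot\psi\rangle=\int_S(1+|m|^2)\bigl(|c|^2-|b|^2\bigr)\,\nu .
\end{equation}
\end{definition}

The coefficients $m$, $b$ and $c$ all transform as sections of $T^2$, so the definition does not depend on the unit frame. Sums of normal representatives are normal.

\begin{proposition}\label{inequality}
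Let $|t|\le1$, and let $v\in\ker d\pi_t$ have a normal representative. Then
\begin{equation}\label{estimate}
(1-|t|^2)\,G\ \ge\ \int_S(1-|m|^2)\bigl(|c+\bar tb|^2+|b+tc|^2\bigr)\,\nu .
\end{equation}
\end{proposition}

\begin{proof}
Put $\gamma=\theta+t\psi$ and $\xi=\dot\theta+t\dot\psi$. Since $|tm|<1$, the form $\gamma$ is an isomorphism $TS\to T$, of type $(1,0)$ on $X_{tm}$. We have $d_A\gamma=0$, and also $d_A\xi=0$ because $\dot A=0$.

The hypothesis says that the variation of the conformal structure of $\gamma$ is induced by a vector field $U$. The covariant Lie derivative of $\gamma$ along $U$ is $d_AV$, where $V=\gamma(U)$. Hence
\[
\xi=d_AV+\phi\,\gamma
\]
for some complex function $\phi$. By Stokes' theorem $\langle d_AV,\xi\rangle=0$, and therefore
\[
\langle\phi\gamma,\phi\gamma\rangle=\langle\xi,\xi\rangle+\langle d_AV,d_AV\rangle .
\]
Stokes' theorem and \eqref{curvature} also give
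\[
\langle d_AV,d_AV\rangle=\re\int_S\tfrac i2\,(d_A^2V)\,\ov V=-\tfrac12\int_S|V|^2\,dA=-2\int_S|V|^2(1-|m|^2)\,\nu .
\]
We conclude that
\begin{equation}\label{bochner}
\langle\xi,\xi\rangle=\int_S|\phi|^2\bigl(1-|tm|^2\bigr)\nu+2\int_S|V|^2\bigl(1-|m|^2\bigr)\nu\ \ge\ 0 .
\end{equation}

Now let $x=|c+\bar tb|^2$ and $y=|b+tc|^2$. By \eqref{normal},
\[
\xi=m\,(\ov c+t\ov b)\,\theta+(b+tc)\,\ov\theta,\qquad\text{so}\qquad \langle\xi,\xi\rangle=\int_S\bigl(|m|^2x-y\bigr)\nu .
\]
Moreover $x-y=(1-|t|^2)(|c|^2-|b|^2)$. Integrating the identity
\[
(1+|m|^2)(x-y)=2\bigl(|m|^2x-y\bigr)+(1-|m|^2)(x+y)
\]
and using \eqref{bochner}, we obtain \eqref{estimate}.
\end{proof}

When $|t|=1$ the left hand side of \eqref{estimate} vanishes. Since $|m|<1$, it follows that
\begin{equation}\label{boundary}
b+tc=0\qquad\text{if $|t|=1$ and $v\in\ker d\pi_t$.}
\end{equation}

\subsection{The form and its sign}
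\begin{proposition}\label{splitting}
Every tangent vector $v$ has a unique normal representative. The tangent space is the direct sum of $L_+$ and $L_-$, and these subspaces are Lagrangian. If $v=v_++v_-$ with $v_\pm\in L_\pm$, then
\begin{equation}\label{Gomega}
G(v)=2\,\omega(v_+,v_-).
\end{equation}
In particular, $G$ is a smooth field of quadratic forms on $\M(S)$.
\end{proposition}

\begin{proof}
Let $v\in L_\pm$ and put $e=\theta\pm\psi$. The metric $|e|^2$ has constant curvature $-4$ and its class in $\T(S)$ does not vary, so its variation is a Lie derivative. After subtracting an infinitesimal automorphism we may assume that $\dot e=0$. Differentiating $d_Ae=0$ gives $\dot A\wedge e=0$, and so $\dot A=0$ because $\dot A$ is real.

Write $\dot\theta=a\theta+b\ov\theta$, so that $\dot\psi=\mp\dot\theta$, and put $c=\mp b$. Differentiating $\theta\wedge\ov\psi=0$ gives $b\ov m\pm\ov a=0$, that is, $a=\mp m\ov b=m\ov c$. Hence the representative is normal, with $b\pm c=0$.

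If $v$ lies in both $L_+$ and $L_-$, apply \eqref{boundary} with $t=1$ and $t=-1$ to any normal representative of $v$. We get $b=c=0$. Thus $L_+\cap L_-=0$, and the only normal representative of the zero vector is zero. Each of $L_\pm$ has dimension at least $\dim\T(S)=\frac12\dim\M(S)$, so they are complementary and both have exactly this dimension. By adding, we see that every vector has a normal representative, which is unique.

On $L_\pm$ we have $\dot\psi=\mp\dot\theta$, so \eqref{omega} vanishes there by the symmetry of the pairing. For $v=v_++v_-$ we have $\dot\theta=\dot\theta_++\dot\theta_-$ and $\dot\psi=-\dot\theta_++\dot\theta_-$. Then \eqref{G} and \eqref{omega} give
\[
G(v)=4\langle\dot\theta_+,\dot\theta_-\rangle,\qquad \omega(v_+,v_-)=2\langle\dot\theta_+,\dot\theta_-\rangle ,
\]
which is \eqref{Gomega}. Finally, $d\pi_{\pm1}$ have constant rank, so $L_\pm$ are smooth subbundles.
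\end{proof}

\begin{corollary}\label{signs}
The form $G$ has the following properties.
\begin{enumerate}
\item It is positive definite on $\ker d\pi_t$ if $|t|<1$, and it vanishes on $\ker d\pi_t$ if $|t|=1$.
\item It is negative definite on the tangent spaces of the zero section $\{Q=0\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $|t|<1$, the right hand side of \eqref{estimate} is positive unless $b=c=0$. If $|t|=1$, then $|b|=|c|$ by \eqref{boundary}. This proves (1). Along the zero section $\psi=0$, so $\dot Q=\theta\ov{\dot\psi}$. A vector tangent to the zero section therefore has $c=0$, and (2) follows from \eqref{G}.
\end{proof}

\section{Coordinates coming from the conformal limit}\label{sec:main}

We can now state and prove the main result. For $\bR\in(0,1)^n$ and $\bt=(t_1,\dots,t_n)\in\CC^n$ with $|t_j|\le1$, let
\[
\Phi_{\bR,\bt}=(\pi_{t_1}\times\dots\times\pi_{t_n})\circ\iota_\bR\colon\Def(M)\longrightarrow\T(\partial M).
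\]

\begin{theorem}\label{main}
The map $\Phi_{\bR,\bt}$ is a local diffeomorphism. If $|t_j|<1$ for all $j$, then it is a diffeomorphism.
\end{theorem}

\begin{remark}
By Proposition~\ref{surface}, the map $\Phi_{\bR,\mathbf 0}$ records the conformal classes of the second fundamental forms of the $k_j$-surfaces. Together with \eqref{tau}, this gives statements (1) and (2) of the introduction. The boundary of $M$ is allowed to be compressible, and Fuchsian structures are not excluded.
\end{remark}

\begin{proof}
Let $G_j$ be the form $G$ of the factor $\M(S_j)$. For $\sigma\in\Def(M)$, consider the quadratic form
\[
\Gamma_\bR(w)=\sum_j\delta_j\,G_j\bigl(d\iota_\bR(w)\bigr),\qquad w\in T_\sigma\Def(M).
\]
We show in Lemma~\ref{negative} below that it is negative definite. If $d\Phi_{\bR,\bt}(w)=0$, then the $j$-th component of $d\iota_\bR(w)$ lies in $\ker d\pi_{t_j}$ for every $j$. By Corollary~\ref{signs}(1) we have $\Gamma_\bR(w)\ge0$, and so $w=0$. The source and the target have the same dimension, hence $\Phi_{\bR,\bt}$ is a local diffeomorphism.

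Assume now that all $|t_j|<1$. By \eqref{infinity} and two applications of \eqref{distance}, the $j$-th components of $\Phi_{\bR,\bt}(\sigma)$ and $\AB(\sigma)$ are at Teichm\"uller distance at most
\begin{equation}\label{bounded}
\artanh|t_j|+\artanh R_j^2 .
\end{equation}
Closed balls of the Teichm\"uller metric are compact and $\AB$ is a homeomorphism, so $\Phi_{\bR,\bt}$ is proper. A proper local diffeomorphism between connected manifolds is a covering. Since $\T(\partial M)$ is simply connected, $\Phi_{\bR,\bt}$ is a diffeomorphism.
\end{proof}

\begin{lemma}\label{negative}
For every $\sigma\in\Def(M)$ and every $\bR\in(0,1)^n$, the form $\Gamma_\bR$ is negative definite.
\end{lemma}

\begin{proof}
We first show that $\Gamma_\bR$ is non-degenerate. Identify $T_\sigma\Def(M)$ with the subspace $W$ of Proposition~\ref{lagrangian}. By Proposition~\ref{splitting}, the subspaces $L_+$ and $L_-$ are complementary and Lagrangian for $\omega_\bR$, and $\Gamma_\bR(v)=2\omega_\bR(v_+,v_-)$ for $v\in W$. Since $W$ is also Lagrangian, for $v,v'\in W$ we have
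\[
0=\omega_\bR(v,v')=\omega_\bR(v_+,v'_-)-\omega_\bR(v'_+,v_-).
\]
Hence the symmetric bilinear form associated with $\Gamma_\bR$ is $(v,v')\mapsto2\omega_\bR(v_+,v'_-)$.

Suppose that $v$ lies in its kernel. The projection $W\to L_-$ is injective because $W\cap L_+=0$, so it is onto by dimension. Thus $v_+$ is $\omega_\bR$-orthogonal to $L_-$. It is also orthogonal to $L_+$, and therefore $v_+=0$. Then $v\in W\cap L_-=0$.

Keep $\sigma$ fixed. The forms $\Gamma_\bR$ on the vector space $T_\sigma\Def(M)$ are non-degenerate and depend continuously on $\bR$ in the connected set $(0,1)^n$. They therefore all have the same signature, which we compute at the conformal limit. Take $\bR=(R,\dots,R)$. The map $\iota_\bR$ is smooth up to $R=0$, so
\[
\lim_{R\to0}\ \frac{\Gamma_\bR}{R^{-2}-R^2}=\sum_jG_j\circ d\iota_{\mathbf 0}.
\]
By \eqref{infinity} and Theorem~\ref{ab}, the map $\iota_{\mathbf 0}$ is a diffeomorphism onto the zero section of $\M(\partial M)$. The limit is thus negative definite, by Corollary~\ref{signs}(2). Consequently $\Gamma_\bR$ is negative definite for small $R$, and so for all $\bR$.
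\end{proof}

\section{Geometric interpretation of the results}\label{sec:interpretation}

\subsection{Quasi-Fuchsian manifolds}
Let $M=S\times[0,1]$. Its boundary consists of $S$ and the oppositely oriented surface $\ov S$, and $\Def(M)$ is quasi-Fuchsian space. In terms of the connections \eqref{family}, Theorem~\ref{main} says that Bers' theorem persists away from the conformal limit.

\begin{corollary}\label{bers}
Let $R,R'\in[0,1)$, $X\in\T(S)$ and $Y\in\T(\ov S)$. There is a unique pair
\[
(q,q')\in H^0(X,K^2)\times H^0(Y,K^2)
\]
such that $\cP_R(X,q)$ and $\cP_{R'}(Y,q')$ are the two projective structures at infinity of a quasi-Fuchsian manifold. This pair depends smoothly on $(X,Y)$.
\end{corollary}

\begin{proof}
We must show that the map sending $\sigma$ to the base points of $\cP_R^{-1}(Z_1(\sigma))$ and $\cP_{R'}^{-1}(Z_2(\sigma))$ is a diffeomorphism onto $\T(S)\times\T(\ov S)$. If $R,R'>0$, this map is $\Phi_{(R,R'),\mathbf 0}$. If one of the parameters is zero, the corresponding component of the map is the conformal structure at infinity. By \eqref{infinity}, this is obtained by choosing any $R_j\in(0,1)$ and $t_j=R_j^2$. In every case Theorem~\ref{main} applies.
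\end{proof}

We also obtain an analogue of the Bers embedding for each member of the family.

\begin{corollary}\label{slice}
Fix $X$ and $R\in[0,1)$. The set of $q\in H^0(X,K^2)$ for which $\cP_R(X,q)$ lies at infinity of a quasi-Fuchsian manifold is open and bounded. For any $R'\in[0,1)$, the map $Y\mapsto q$ of Corollary~\ref{bers} is a diffeomorphism from $\T(\ov S)$ onto this set.
\end{corollary}

\begin{proof}
A quasi-Fuchsian manifold is determined by its holonomy, and both $\Def(M)$ and $\Pro(S)$ are locally diffeomorphic to the character variety. Hence $Z_1\colon\Def(M)\to\Pro(S)$ is an open embedding, and so is $\cP_R^{-1}\circ Z_1$. In the coordinates of Corollary~\ref{bers}, the latter map is $(X,Y)\mapsto(X,q)$. Its restriction to a fixed $X$ is therefore an open embedding into $H^0(X,K^2)$, whose image is the set in the statement.

By \eqref{distance}, the conformal structures underlying these projective structures stay in a compact subset of $\T(S)$. Their developing maps are injective, so their Schwarzian derivatives satisfy the Kraus--Nehari bound \cite{dumas}. They thus form a relatively compact subset of $\Pro(S)$, and boundedness follows from the continuity of $\cP_R^{-1}$.
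\end{proof}

The individual terms of the sum $\Gamma_\bR$ have no sign, as one can see at the Fuchsian locus.

\begin{example}
Let $\sigma$ be Fuchsian. Describe a tangent vector by the variations of the two conformal structures at infinity, viewed as harmonic Beltrami differentials $\beta_1,\beta_2$ on the same Riemann surface. On the first end $m=0$, and the coefficients $b,c$ of the normal representative are harmonic. The two off-diagonal entries of \eqref{unitary} give the two structures at infinity, so
\[
b+R_1^2c=\beta_1,\qquad b+R_1^{-2}c=\beta_2 .
\]
It follows that $\delta_1G_1=R_1^2\|\beta_2\|^2-R_1^{-2}\|\beta_1\|^2$, where the norms are $L^2$ norms. Adding the term of the second end, we find
\[
\Gamma_\bR=-(R_1^{-2}-R_2^2)\,\|\beta_1\|^2-(R_2^{-2}-R_1^2)\,\|\beta_2\|^2 ,
\]
in agreement with Lemma~\ref{negative}.
\end{example}

\subsection{Reciprocity}
Mazzoli \cite{mazzoli} expressed Kleinian reciprocity for $k$-surfaces by saying that $\Def(M)$ is a Lagrangian submanifold of the cotangent bundle of $\T(\partial M)$. Theorem~\ref{main} shows that this submanifold is a graph, as it is in McMullen's theorem \cite{mcmullen}. The differentials $q_j$ may therefore be regarded as functions on $\T(\partial M)$.

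\begin{corollary}
Let $M$ be as in Theorem~\ref{main} and let $\bR\in(0,1)^n$. The $1$-form $\sum_j(1-R_j^4)\,q_j$ on $\T(\partial M)$ is the differential of a smooth function.
\end{corollary}

\begin{proof}
We have $\delta_jR_j^2=1-R_j^4$. So the form is the pull-back of $\sum_j\delta_j\lambda_j$ by the section $\iota_\bR\circ\Phi_{\bR,\mathbf 0}^{-1}$, where $\lambda_j$ is the Liouville form of $\M(S_j)$. It is closed by Proposition~\ref{lagrangian}, and $\T(\partial M)$ is contractible.
\end{proof}

\subsection{Further questions}
The bound \eqref{bounded} degenerates as $R_j\to1$, when the $k_j$-surface approaches the convex core. It would be interesting to find the limiting shape of the domains of Corollary~\ref{slice}, after a suitable rescaling, and to compare it with the coordinates of \cite{ds24,ds26}.

The family $\nabla_R$ also exists on the Hitchin components of higher rank \cite{dfk}. One may ask whether two such families, on oppositely oriented Riemann surfaces, meet transversally along a distinguished set of Anosov representations. Our argument would need a substitute both for the form $G$ and for Theorem~\ref{rigidity}.

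\end{document}
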